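\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\KL}{D_{KL}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Law}{\operatorname{Law}}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]

\begin{document}

\title{Optimal uniform-in-time entropy estimates for Stochastic Gradient Langevin Dynamics with Lipschitz gradients}
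\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the KL-divergence between Stochastic Gradient Langevin Dynamics (SGLD) with step size $\eta$ and the Langevin diffusion is $O(\eta^2)$, uniformly for large times, if the stochastic gradients are Lipschitz, their noise has a third moment, and the target satisfies a log-Sobolev inequality. With a fourth moment the bound holds at all times. No convexity, Lipschitz Hessian, dissipativity, bounded noise or warm start is needed, and decreasing step sizes are allowed. With $p\in[2,3]$ moments the rate is $\eta^{p-1}$, and this exponent is optimal. For exact $L$-Lipschitz gradients and log-Sobolev constant $\alpha$, the bias is $O(L^3d\eta^2/\alpha)$ in dimension $d$. We show that this is optimal in all four parameters when $L/\alpha\lesssim d$.
\end{abstract}

\section{Introduction}

Stochastic Gradient Langevin Dynamics (SGLD), due to Welling and Teh \cite{WT}, is a standard method for sampling from a density $\pi\propto e^{-U}$ on $\R^d$ when only random estimates of $\nabla U$ are affordable. Li and Wang \cite{LW} proved that its KL-divergence from the Langevin diffusion is $O(\eta^2)$ uniformly in time, where $\eta$ is the step size. Besides Lipschitz gradients and a log-Sobolev inequality (LSI), they assume Lipschitz Hessians, dissipativity, bounded gradient noise and a two-sided warm start. In this paper we remove these four hypotheses and determine how many moments of the noise the rate $\eta^2$ requires.

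We first describe the algorithm. Put $b=-\nabla U$. The Langevin diffusion is
\begin{equation}\label{eq:LD}
dX_t=b(X_t)\,dt+\sqrt2\,dW_t .
\end{equation}
Let $b^\xi$ be a random vector field with $\E b^\xi=b$, and let $\xi_0,\xi_1,\dots$ be independent copies of $\xi$, independent of $W$ and of the initial point. Given steps $\eta_k$ and $T_k=\sum_{i<k}\eta_i\to\infty$, the interpolated SGLD is
\begin{equation}\label{eq:SGLD}
\bar X_t=\bar X_{T_k}+(t-T_k)\,b^{\xi_k}(\bar X_{T_k})+\sqrt2\,(W_t-W_{T_k}),\qquad t\in[T_k,T_{k+1}].
\end{equation}
For $b^\xi=b$ this is the Unadjusted Langevin Algorithm (ULA). The laws of $X_t$ and $\bar X_t$ are denoted by $\rho_t$ and $\bar\rho_t$, with $\bar\rho_0=\rho_0$. An inverse temperature $\beta$ is included by replacing $(U,b^\xi,\eta_k)$ with $(\beta U,\beta b^\xi,\eta_k/\beta)$. Below, $L$ is the Lipschitz constant of the gradients, $\alpha$ is the LSI constant of $\pi$, and $\kappa=L/\alpha$.

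For ULA under an LSI and a Lipschitz gradient, Vempala and Wibisono \cite{VW} bounded the KL bias by $O(\kappa Ld\eta)$. Mou, Flammarion, Wainwright and Bartlett \cite{MFWB} reached second order in $\eta$, on finite time intervals, by assuming a Lipschitz Hessian. The proof in \cite{LW} builds on theirs. Das, Nagaraj and Raj \cite{DNR} obtained KL bounds for SGLD without higher smoothness, at first order in $\eta$.

Much more has recently become known for \emph{strongly convex} $U$ in the \emph{Wasserstein} distance. Pedrotti and Whalley \cite{PeW} proved that the squared bias of ULA satisfies $\alpha W_2^2\lesssim L^2d\eta^2$ without a Lipschitz Hessian, and Chen, Chewi, Lu and Zhang \cite{CCLZ} obtained sharp rates for midpoint schemes. For SGLD with mean-square Lipschitz noise, Paulin and Whalley \cite{PaW} proved $W_2=O(\eta)$ under a fourth moment and $W_2=O(\eta^{1/2})$ under a second moment. Xiong and Rao \cite{XR} treated sub-Gaussian noise with no regularity. Both of the last two papers show that finite variance is not enough for first order. All these upper bounds use Wasserstein contraction. To our knowledge, a KL bound of order $\eta^2$ without higher smoothness was not known, even for ULA.

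An informal version of our result follows; see Theorem \ref{thm:main} for the precise one.

\begin{theorem*}
Suppose that every $b^\xi$ is $L$-Lipschitz, that $\E|b^\xi(0)|^p<\infty$ for some $p\ge2$, and that $\pi$ satisfies an LSI. Let $\rho_0$ have compact support, or finite $\chi^2$-divergence from $\pi$. Then for small constant step size $\eta$,
\[
\sup_{t\ge1/L}\KL(\bar\rho_t\|\rho_t)\le C\eta^{\min(2,\,p-1)},
\]
with $C$ independent of $\eta$. If $p\ge4$, the supremum may be taken over all $t\ge0$.
\end{theorem*}

The contributions can be summarized as follows.
\begin{itemize}
\item \emph{Results.} The exponent $\min(2,p-1)$ is optimal, so three moments is the threshold for the rate $\eta^2$. For bounded noise the constant is linear in $d$. For ULA the bias is $O(\kappa L^2d\eta^2)$, which is optimal for $\kappa\lesssim d$. The number of iterations needed for $\KL\le\varepsilon^2$ under an LSI thus drops from $\tilde O(\kappa^2d/\varepsilon^2)$ in \cite{VW} to $\tilde O(\kappa^{3/2}\sqrt d/\varepsilon)$.
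\item \emph{Methods.} We prove a local estimate for the transition kernels over a time of order $1/L$, and add up the local errors by hypercontractivity. To dispense with the warm start, we show that $\rho_t$ satisfies an LSI with constant $\alpha/70$ after a burn-in time.
\end{itemize}

The reason a Lipschitz gradient suffices is the following. The proofs in \cite{MFWB,LW} bound the effective drift error of the scheme in $L^2$. For a merely Lipschitz drift this error can be of order $\sqrt\eta$. However, it is of order $\eta$ when tested against a function with one more derivative. We gain that derivative by letting the diffusion smooth each error before measuring it. This alone would lose a factor $\log(1/\eta)$, which we recover by a square function estimate.

Section \ref{sec:pre} collects classical facts. Section \ref{sec:main} states the main theorem and derives it from the local estimate, which is proved in Section \ref{sec:local}. Section \ref{sec:disc} contains sampling guarantees, lower bounds and the limitations of our results. Some auxiliary proofs are in the Appendix.

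\section{Preliminaries}\label{sec:pre}

We write $|\cdot|$ for the Euclidean or Frobenius norm, $A:B$ for the Frobenius product, and $\|\cdot\|$ for the norm of $L^2(\mathbb P)$. The letters $c,C$ and the symbol $\lesssim$ refer to universal constants. The semigroup of \eqref{eq:LD} is $P_t$, its generator is $\cL=\Delta+b\cdot\nabla$, and $H_t=e^{t\Delta}$.

\subsection{Langevin diffusion and functional inequalities}

We use the Donsker--Varadhan formula
\begin{equation}\label{eq:DV}
\KL(\mu\|\nu)=\sup_\varphi\,\{\mu(\varphi)-\log\nu(e^\varphi)\},
\end{equation}
in which $\varphi$ may be restricted to $C_c^\infty$. A measure $\nu$ satisfies LSI$(\alpha)$ if $2\alpha\KL(\mu\|\nu)\le I(\mu\|\nu):=\mu(|\nabla\log\frac{d\mu}{d\nu}|^2)$ for all $\mu$.

Suppose that $\pi$ satisfies LSI$(\alpha)$ and that $b$ is $L$-Lipschitz. Let $x_\pi$ be the mean of $\pi$, and write $\|h\|_p=\pi(h^p)^{1/p}$. The following facts are known; see \cite{BGL}, and also \cite{VW} for (F2) and \cite{MOS} for the second half of (F3).
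\begin{itemize}
\item[(F1)] $\alpha\le L$, $\ \pi(|x-x_\pi|^2)\le d/\alpha$, and $\alpha W_2^2(\mu,\pi)\le2\KL(\mu\|\pi)$.
\item[(F2)] The density $h_t=d\rho_t/d\pi$ satisfies $h_t=P_th_0$ and $\log\pi(h_t^2)\le e^{-\alpha t}\log\pi(h_0^2)$.
\item[(F3)] Let $h>0$ and $e^{2\alpha t}\ge\frac{q-1}{p-1}$. Then $\|P_th\|_q\le\|h\|_p$ if $1<p<q$, and $\|P_th\|_q\ge\|h\|_p$ if $q<p<1$.
\item[(F4)] For $P=P_{1/L}$ and $h>0$, $\ |\nabla Ph|^2/Ph\le3L\,[P(h\log h)-Ph\log Ph]$.
\end{itemize}
Since $\pi(b)=0$, (F1) gives
\begin{equation}\label{eq:bgrowth}
|b(x)|^2\le2L^2|x-x_\pi|^2+2\kappa Ld .
\end{equation}

\subsection{Diffusions with Lipschitz drift}

Let $\cP_{u,v}$ be the transition operators of $dZ=b_u(Z)\,du+\sqrt2\,dW$, where each $b_u$ is $L$-Lipschitz. Let $\cP=\cP_{0,\delta}$ with $\delta\le1/L$. Up to time $\delta$, two solutions driven by the same $W$ stay within $e$ times their initial distance. The gradient, Bismut and Harnack estimates read (see \cite{Wang})
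\begin{equation}\label{eq:classical}
|\nabla\cP f|\le e\,\cP|\nabla f|,\qquad
|\nabla\cP f|^2\lesssim\delta^{-1}\cP|f|^2,\qquad
(\cP f(y+z))^2\le e^{C|z|^2/\delta}\,\cP f^2(y).
\end{equation}
Summing over components, the second estimate also holds for tensor-valued $f$.

\begin{lemma}\label{lem:semigroup}
Let the drifts and $f$ be smooth in space with bounded derivatives. If $|z|\lesssim\sqrt\delta$, then
\begin{equation}\label{eq:shift}
|\nabla\cP f(y+z)|^2+\delta\,|\nabla^2\cP f(y+z)|^2\lesssim\cP|\nabla f|^2(y).
\end{equation}
Moreover, for $s\le1/L$,
\begin{equation}\label{eq:commute}
|\nabla^2P_sf-P_{s/2}\nabla P_{s/2}\nabla f|^2\lesssim L^2s\,P_s|\nabla f|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Duhamel's formula gives
\begin{equation}\label{eq:duhamel}
\nabla\cP f=\cP\nabla f+\int_0^\delta\cP_{0,u}\big(\nabla b_u^\top\nabla\cP_{u,\delta}f\big)\,du .
\end{equation}
Differentiating and using \eqref{eq:classical}, we get $|\nabla^2\cP f-\nabla\cP\nabla f|^2\lesssim L^2\delta\,\cP|\nabla f|^2$. This proves \eqref{eq:shift} for $z=0$.

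For general $z$, split $\cP=\cP'\cP''$ at time $\delta/2$. By the case $z=0$, the left side of \eqref{eq:shift} is at most $C\cP'[(\cP''|\nabla f|)^2](y+z)$. Couple the solutions from $y+z$ and $y$ synchronously up to time $\delta/2$, and apply the Harnack estimate to $\cP''$.

Finally, \eqref{eq:duhamel} on $[0,s/2]$, applied to $P_{s/2}\nabla f$, gives $|\nabla P_s\nabla f-P_{s/2}\nabla P_{s/2}\nabla f|^2\lesssim L^2sP_s|\nabla f|^2$. Together with the first bound of the proof, this is \eqref{eq:commute}.
\end{proof}

\section{Main results}\label{sec:main}

\subsection{Assumptions}

\begin{assumption}\label{ass:b}
Every $b^\xi$ is $L$-Lipschitz, $\E|b^\xi(0)|^2<\infty$, and $\E b^\xi=b$.
\end{assumption}

\begin{assumption}\label{ass:pi}
The measure $\pi\propto e^{-U}$ satisfies LSI$(\alpha)$.
\end{assumption}

Write $\zeta^\xi=b^\xi-b$ for the noise. We measure its size in one of two ways. Case (G) always applies. Case (B) applies when $\sup_x|\zeta^\xi(x)|$ is square integrable, and gives better constants. For $K\ge d$ and $J\ge1$ we define
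\[
\begin{array}{llll}
\text{(B)}&\sigma_\xi=\sup_x|\zeta^\xi(x)|,&M_K=(L+\sigma^2)(LK+\sigma^2),&\bar\eta_{K,J}=\min\{\sigma^{-2},[JL(L+\sigma^2)]^{-1/2}\},\\[4pt]
\text{(G)}&\sigma_\xi=|\zeta^\xi(x_\pi)|,&M_K=(\sigma^2+\kappa LK)^2,&\bar\eta_{K,J}=(\sigma^2+J\kappa LK)^{-1},
\end{array}
\]
where $\sigma^2=\E\sigma_\xi^2$. The tails of the noise enter through the following quantity, defined for a random variable $a\ge0$:
\begin{equation}\label{eq:tail}
\cT(a;\eta,t):=\E\min\Big\{\eta a^2,\frac{\eta^3a^4}{t\vee\eta}\Big\}\le\eta^{p-1}(t\vee\eta)^{1-p/2}\,\E a^p,\qquad 2\le p\le4 .
\end{equation}
We put $\cE_K(\eta)=M_K\eta^2+\cT(\sigma_\xi;\eta,1/L)$. Both $\cT$ and $\cE_K$ are nondecreasing in $\eta$.

We call $\rho_0$ \emph{$R$-admissible} if either $\log\pi\big((d\rho_0/d\pi)^2\big)\le R$, or $\rho_0=\delta_x$ with $L|x-x_\pi|^2+\kappa d\le R$. The assumptions of \cite{LW} place us in case (B), with $\sigma_\xi$ bounded and $R=\log\lambda$ for a $\lambda$-warm start.

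\subsection{Auxiliary results}

\subsubsection{Exponential moments and propagation of the LSI}

We shall need reference measures $\nu$ that satisfy
\begin{equation}\label{eq:expmom}
\nu\big(e^{\alpha|y-x_\pi|^2/8}\big)\le e^K,\qquad \nu\big(e^{|b|^2/(8L)}\big)\le e^K .
\end{equation}
The next two statements hold under Assumptions \ref{ass:b} and \ref{ass:pi}. They are proved in the Appendix.

\begin{lemma}\label{lem:moments}
The measure $\pi$ satisfies \eqref{eq:expmom} with $K=d$. If $\rho_0$ is $R$-admissible, then $\log\pi(h_t^2)\lesssim R$ for $t\ge1/(4L)$. For these $t$, and for $t=0$, the law $\rho_t$ satisfies \eqref{eq:expmom} with $K=C(d+R)$.
\end{lemma}

\begin{proposition}\label{prop:LSI}
If $\rho_0$ is $R$-admissible, then $\rho_t$ satisfies LSI$(\alpha/70)$ for all $t\ge t_*:=C\alpha^{-1}\log(\kappa(3+R))$.
\end{proposition}

\subsubsection{Accumulation of local errors}

\begin{proposition}\label{prop:accumulate}
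Let $Q$ be a Markov kernel and put $\epsilon(x)=\KL(\delta_xQ\|\delta_xP_T)$. For all $\mu,\nu$,
\begin{equation}\label{eq:chain}
\KL(\mu Q\|\nu P_T)\le\KL(\mu\|\nu)+\mu(\epsilon).
\end{equation}
If $\nu P_u$ satisfies LSI$(\alpha')$ for all $u\in[0,T]$, then
\begin{equation}\label{eq:contract}
\KL(\mu Q\|\nu P_T)\le e^{-\alpha'T}\KL(\mu\|\nu)+2\mu(\epsilon).
\end{equation}
\end{proposition}

\begin{proof}
The first bound follows from the chain rule and data processing. For the second we run Gross's argument \cite{Gross} along $\nu_u=\nu P_u$. Let $\varphi\in C_c^\infty$, $g=P_{T-u}e^{\varphi/2}$ and $p=p(u)=1+e^{2\alpha'(T-u)}$. Since $(\partial_u+\cL)g=0$,
\[
\nu_u(g^p)\,\frac{d}{du}\log\|g\|_{L^p(\nu_u)}=(p-1)\,\nu_u(g^{p-2}|\nabla g|^2)+\frac{p'}{p^2}\Ent_{\nu_u}(g^p)\ge0,
\]
by the LSI and $p'=-2\alpha'(p-1)$. With $p_0=p(0)$ this gives $\frac2{p_0}\log\nu\big((P_Te^{\varphi/2})^{p_0}\big)\le\log\nu_T(e^\varphi)$. Two applications of \eqref{eq:DV} now yield
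\[
\mu Q(\varphi)\le2\mu(\epsilon)+2\mu\big(\log P_Te^{\varphi/2}\big)\le2\mu(\epsilon)+\frac2{p_0}\KL(\mu\|\nu)+\log\nu_T(e^\varphi).
\]
Take the supremum over $\varphi$ and note that $2/p_0\le e^{-\alpha'T}$.
\end{proof}

\subsection{Main theorem: uniform-in-time error of SGLD}

Fix a partition $0=t_0<\dots<t_n=T$ with $T\le1/L$ and mesh at most $\eta$. Let $Q$ be the transition kernel of SGLD along this partition, and let $\epsilon(x)=\KL(\delta_xQ\|\delta_xP_T)$. The following local estimate is the core of the paper. It uses neither the LSI nor the fact that $b$ is a gradient.

\begin{proposition}\label{prop:local}
Let Assumption \ref{ass:b} hold and fix $x\in\R^d$. Suppose that $|\zeta^\xi(y)|\le a_\xi+\ell|y-x|$ for all $y$, where $0\le\ell\le2L$. Put $\bar a^2=\E a_\xi^2$ and $G=Ld+|b(x)|^2$. If $\eta\bar a^2<1/2$, then
\[
\epsilon(x)\lesssim\eta^2\big(L+\bar a^2+\ell^2G/L^2\big)(G+\bar a^2)+\cT(a_\xi;\eta,T).
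\]
In particular, for ULA, $\epsilon(x)\lesssim\eta^2(L^2d+L|b(x)|^2)$.
\end{proposition}

In the Appendix we average this bound over the starting point, with the following result.

\begin{lemma}\label{lem:average}
Let Assumptions \ref{ass:b} and \ref{ass:pi} hold, let $\nu$ satisfy \eqref{eq:expmom} with $K\ge d$, and let $\eta\le c\bar\eta_{K,1}$. Then for every $\mu$,
\[
\mu(\epsilon)\lesssim M_K\eta^2+\cT(\sigma_\xi;\eta,T)+\gamma\KL(\mu\|\nu),
\]
where $\gamma=\eta^2L(L+\sigma^2)$ in case (B) and $\gamma=\eta\kappa Ld$ in case (G).
\end{lemma}

Let $\eta(s)=\eta_k$ for $s\in[T_k,T_{k+1})$, and $\eta(s)=\eta_0$ for $s<0$.

\begin{theorem}\label{thm:main}
Let Assumptions \ref{ass:b} and \ref{ass:pi} hold, and let $(\eta_k)$ be non-increasing.
\begin{itemize}
\item[(a)] If $\eta_0\le c\bar\eta_{d,\kappa}$, then for every $\rho_0$ and every $t\ge1/L$,
\[
\KL(\bar\rho_t\|\pi)\le e^{-c\alpha t}\KL(\rho_0\|\pi)+CL\int_{-1/L}^te^{-c\alpha(t-s)}\,\cE_d(\eta(s))\,ds .
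\]
\item[(b)] Let $\rho_0$ be $R$-admissible, and put $K=d+R$ and $J=\kappa\log(\kappa(3+R))$. If $\eta_0\le c\bar\eta_{K,J}$, then for every $t>0$,
\[
\KL(\bar\rho_t\|\rho_t)\lesssim L\int_{-1/L}^te^{-c\alpha(t-s-t_*)_+}\,\cE_K(\eta(s))\,ds+\one_{\{t<1/L\}}\,\cT(\sigma_\xi;\eta_0,t).
\]
\end{itemize}
\end{theorem}

By joint convexity of $\KL$, part (b) extends to mixtures of $R$-admissible laws, and so to every compactly supported $\rho_0$.

\begin{proof}
For $t<1/L$, part (b) is \eqref{eq:chain} combined with Lemmas \ref{lem:moments} and \ref{lem:average} for $\mu=\nu=\rho_0$.

Let $t\ge1/L$. Since $\eta_0\le1/(4L)$, we can choose $0=s_0<\dots<s_N=t$ such that $s_j$ is a grid point for $j<N$ and $\tau_j=s_{j+1}-s_j\in[\frac1{4L},\frac1L]$. The mesh in the $j$-th block is at most $\eta(s_j)$.

(a) Put $E_j=\KL(\bar\rho_{s_j}\|\pi)$. The step size condition gives $\gamma\le c/\kappa$, while $\alpha\tau_j\ge1/(4\kappa)$. By \eqref{eq:contract} and Lemma \ref{lem:average} with $\nu=\pi$,
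\[
E_{j+1}\le(e^{-\alpha\tau_j}+C\gamma)E_j+C\cE_d(\eta(s_j))\le e^{-\alpha\tau_j/2}E_j+C\cE_d(\eta(s_j)).
\]
Iterate this inequality. By monotonicity, $\cE_d(\eta(s_j))\le4L\int_{s_j-1/(4L)}^{s_j}\cE_d(\eta(s))\,ds$. These intervals are disjoint, and the exponential weight varies by a bounded factor over a time $2/L$. This proves (a).

(b) Put $E_j=\KL(\bar\rho_{s_j}\|\rho_{s_j})$, so that $E_0=0$. Now $\gamma\le c/J$, and Lemma \ref{lem:average} applies with $\nu=\rho_{s_j}$. If $s_j<t_*$, then \eqref{eq:chain} gives
\[
E_{j+1}\le(1+C\gamma)E_j+C\cE_K(\eta(s_j)).
\]
There are $O(J)$ such indices, so the product of the factors $1+C\gamma$ is bounded. If $s_j\ge t_*$, then Proposition \ref{prop:LSI} and \eqref{eq:contract} give the same inequality with $e^{-c\alpha\tau_j}$ in place of $1+C\gamma$. Hence $E_N\lesssim\sum_je^{-c\alpha(t-s_j-t_*)_+}\cE_K(\eta(s_j))$, and we conclude as in (a).
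\end{proof}

Using \eqref{eq:tail} and $Lt_*\lesssim J$, we obtain the following.

\begin{corollary}[Constant step size]\label{cor:constant}
Let $\eta_k=\eta$ and $2\le p\le4$. In the setting of Theorem \ref{thm:main}(a), for $t\ge1/L$,
\[
\KL(\bar\rho_t\|\pi)\le e^{-c\alpha t}\KL(\rho_0\|\pi)+C\kappa\big(M_d\eta^2+L^{p/2-1}\E\sigma_\xi^p\,\eta^{p-1}\big).
\]
In the setting of Theorem \ref{thm:main}(b),
\[
\sup_{t\ge1/L}\KL(\bar\rho_t\|\rho_t)\lesssim J\big(M_K\eta^2+L^{p/2-1}\E\sigma_\xi^p\,\eta^{p-1}\big),\qquad
\sup_{t\ge0}\KL(\bar\rho_t\|\rho_t)\lesssim J\big(M_K+\E\sigma_\xi^4\big)\eta^2 .
\]
\end{corollary}

\section{Proof of the local estimate}\label{sec:local}

\subsection{Overview}

The proof of Proposition \ref{prop:local} has four steps.
\begin{enumerate}
\item We join $\delta_x$ to $\delta_xQ$ by the laws of a process that follows the scheme up to a time $r$ and then the diffusion for a time $s$ comparable to $T-r$. The KL-divergence is bounded by the action of this curve. This is a dual form of the entropy estimate in \cite{BRS}. Processes that switch dynamics were used for entropy bounds in \cite{RW}.
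\item The discretization part of the action pairs $\nabla b$ with the Hessian of a smoothed test function. We expand both factors as martingales and show that only the spatial scale $\sqrt s$ of $\nabla b$ contributes substantially. The scales then add up in $L^2$.
\item Noise of size at most about $\sqrt{T-r}/\eta$ is handled by comparison with an independent copy of the batch, an idea taken from \cite{LW}, and by the Harnack inequality.
\item Larger noise is removed by a shift of the path spread over all of $[0,T]$. See \cite{AC} for shifts in the analysis of discretizations.
\end{enumerate}
Replacing $\eta$ by $\eta\wedge T$, we assume $\eta\le T\le1/L$. We may also assume that $b^\xi$ and $b$ are smooth, with derivatives of each positive order bounded uniformly in $\xi$. Indeed, mollification preserves the Lipschitz constants and changes $a_\xi$ and $b(x)$ by arbitrarily small amounts. The laws converge weakly, and $\KL$ is lower semicontinuous.

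In this section $\eta_k=t_{k+1}-t_k$ and $\varrho_k=\sqrt{T-t_k+\eta}\,/\eta$. Since $z>\varrho_k$ forces $T-t_k<\eta^2z^2$, we have
\begin{equation}\label{eq:count}
\sum_k\eta_k\one_{\{z>\varrho_k\}}\le\min(T,\eta^2z^2),\qquad z\ge0 .
\end{equation}

\subsection{Integration by parts}

Let $\cF_u=\cF_0\vee\sigma(W_v:v\le u)$, with $\cF_0$ independent of $W$. Consider
\[
dZ_u=\Phi_u(Z_{\underline u})\,du+\sqrt2\,dW_u,\qquad Z_0=x,
\]
where $\underline u\le u$ is deterministic and the $\Phi_u$ are smooth, $L$-Lipschitz, $\cF_0$-measurable fields. For a Lipschitz function $\phi:[0,T]\to[0,1]$ that vanishes on $[0,u]$, put
\[
\Xi=\frac1{\sqrt2}\int_u^T\big(\phi'(v)I-\phi(\underline v)\nabla\Phi_v(Z_{\underline v})\big)^\top dW_v .
\]
For $\mathbf e\in\R^d$, the path $Z+\varepsilon\phi\mathbf e$ solves the same equation with $W$ shifted by a bounded adapted drift. Differentiating Girsanov's formula at $\varepsilon=0$ gives the Bismut--Driver identity \cite{Driver}
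\begin{equation}\label{eq:IBP}
\E\big[\partial_\varepsilon\Psi(Z+\varepsilon\phi\mathbf e)|_{\varepsilon=0}\,\big|\,\cF_u\big]=\E[\Psi(Z)\,\mathbf e\cdot\Xi\,|\,\cF_u]
\end{equation}
for smooth cylindrical $\Psi$ with bounded derivatives. The conditional covariance matrix of $\Xi$ is at most $C(\int\phi'^2+T^{-1})I$. Bessel's inequality therefore gives, for a tensor-valued random variable $\Psi$,
\begin{equation}\label{eq:Bessel}
\big\|\E[\Psi\otimes\Xi\,|\,\cF_u]\big\|^2\lesssim\Big(\int\phi'^2+T^{-1}\Big)\|\Psi\|^2 .
\end{equation}
No factor of $d$ appears here. We write $\Xi_w$ for the vector associated with $\phi(v)=\min(v/w,1)$, so that $\|\Xi_w\|\lesssim\sqrt{d/w}$.

\begin{lemma}\label{lem:IBP}
Let $\psi$ be a smooth, $\cF_0$-measurable, tensor-valued function with bounded derivatives, and let $v\le T$. Write $\psi(Z_v)=\E[\psi(Z_v)|\cF_0]+\int_0^v\Gamma_u\,dW_u$. Then
\[
\big\|\E[\nabla\psi(Z_v)|\cF_u]\big\|\lesssim\frac{\|\psi(Z_v)\|}{\sqrt{v-u}}\quad\text{for all }u<v,\qquad
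\|\Gamma_u\|\lesssim\frac{\|\psi(Z_v)\|}{\sqrt{v-u}}\quad\text{for a.e. }u<v .
\]
\end{lemma}

\begin{proof}
For the first bound, let $\phi$ rise linearly from $0$ to $1$ on $[u,v]$, and apply \eqref{eq:IBP} and \eqref{eq:Bessel}.

For the second, let $\phi$ rise to $1$ on $[u,u+\theta]$ and fall linearly to $0$ at $v$. The left side of \eqref{eq:IBP} then vanishes. Separate the term $(W_{u+\theta}-W_u)/(\sqrt2\theta)$ from $\Xi$ and apply Bessel's inequality to the rest. This gives
\[
\Big\|\E\Big[\frac1\theta\int_u^{u+\theta}\Gamma_w\,dw\,\Big|\,\cF_u\Big]\Big\|\lesssim\frac{\|\psi(Z_v)\|}{\sqrt{v-u-\theta}} .
\]
Let $\theta\to0$ at the Lebesgue points of $\Gamma$.
\end{proof}

\subsection{The estimate for truncated noise}

\begin{proposition}\label{prop:truncated}
Let $(F_k,\mathsf a_k)$, $k<n$, be independent pairs, independent of $W$, where $F_k$ is an $L$-Lipschitz field, smooth as above. Write $F_k=b+q_k+\zeta_k$, with $q_k$ deterministic and $\E\zeta_k=0$. Assume that
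\[
|\zeta_k(y)|\le\mathsf a_k+V_k(y),\qquad0\le\mathsf a_k\le2\varrho_k,\qquad\E\mathsf a_k^2\le\varsigma^2,
\]
where $V_k\ge0$ is deterministic and of at most linear growth. Let $Y_0=x$ and $dY_u=F_k(Y_{t_k})\,du+\sqrt2\,dW_u$ on $[t_k,t_{k+1}]$. Put
\[
V=\max_kV_k(Y_{t_k}),\qquad B^2=d+T\max_k\|F_k(Y_{t_k})\|^2 .
\]
Then
\begin{multline*}
\KL(\Law(Y_T)\|\delta_xP_T)\lesssim\eta^2L^2B^2+\sum_k\eta_k\|q_k(Y_{t_k})\|^2\\
+\eta^2(\varsigma^2+\E V^2)(\varsigma^2+Ld)+\E\big[V^2\min(T,\eta^2V^2)\big].
\end{multline*}
\end{proposition}

\begin{proof}
We include all the fields in $\cF_0$. The drift of $Y$ at time $u$ is denoted by $\mathsf f_u$, so $\|\mathsf f_u\|\le B/\sqrt T$.

\medskip
\textbf{STEP 1: the action of an interpolating curve.}
Let $r(t)=(2t-T)_+^2/T$ and $\nu_t=\Law(Y_{r(t)})P_{t-r(t)}$. Then $\nu_0=\delta_x$ and $\nu_T=\Law(Y_T)$. For $t\ge T/2$ we regard $t$ and $s=t-r$ as functions of $r\in[0,T]$. Direct computation gives
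\begin{equation}\label{eq:rs}
r'(t)=4\sqrt{r/T},\qquad\tfrac12(T-r)\le s\le\tfrac34(T-r),\qquad T/2\le r+s\le T .
\end{equation}
Suppose that for all smooth bounded $f$ with bounded derivatives,
\begin{equation}\label{eq:N}
\big|\E[(\mathsf f_r-b(Y_r))\cdot\nabla P_sf(Y_r)]\big|\le N(r)\,\nu_t(|\nabla f|^2)^{1/2}.
\end{equation}
For $\varphi\in C_c^\infty$, the function $f_t=\log P_{T-t}e^\varphi$ solves $(\partial_t+\cL)f_t=-|\nabla f_t|^2$. By It\^o's formula,
\[
\frac d{dt}\nu_t(f_t)=-\nu_t(|\nabla f_t|^2)+r'(t)\,\E[(\mathsf f_r-b(Y_r))\cdot\nabla P_sf_t(Y_r)]\le\tfrac14r'(t)^2N(r)^2 .
\]
Integrating and using \eqref{eq:DV}, we obtain
\begin{equation}\label{eq:action}
\KL(\Law(Y_T)\|\delta_xP_T)\le\int_0^T\sqrt{r/T}\,N(r)^2\,dr .
\end{equation}
Fix $r\in(t_k,t_{k+1})$ and normalize $\nu_t(|\nabla f|^2)=1$. Put $g=P_sf$, so that $\|\nabla g(Y_r)\|\le e$. We split
\[
\mathsf f_r-b(Y_r)=q_k(Y_{t_k})+\big(b(Y_{t_k})-b(Y_r)\big)+\zeta_k(Y_{t_k}).
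\]
The first term contributes at most $e\|q_k(Y_{t_k})\|$ to $N$. We denote the contributions of the other two by $N_1$ and $N_2$.

\medskip
\textbf{STEP 2: the discretization error.} We claim that
\begin{equation}\label{eq:N1}
\int_0^T\sqrt{r/T}\,N_1(r)^2\,dr\lesssim\eta^2L^2B^2 .
\end{equation}
We always have $N_1\lesssim L\|Y_r-Y_{t_k}\|\lesssim L\sqrt\eta\,B$. This settles the range $s<\eta$, which has length at most $2\eta$. From now on let $s\ge\eta$.

\emph{(i) Reduction to a pairing of $\nabla b$ and $\nabla^2g$.} For $w\in[t_k,r]$, the martingale $\E[\nabla g(Y_r)|\cF_w]$ has integrand $\sqrt2\,\E[\nabla^2g(Y_r)|\cF_w]$. Hence
\[
\frac d{dw}\E[b(Y_w)\cdot\nabla g(Y_r)]=\E\big[(\nabla b\,\mathsf f_w+\Delta b)(Y_w)\cdot\nabla g(Y_r)+2\nabla b(Y_w):\nabla^2g(Y_r)\big].
\]
Apply \eqref{eq:IBP} to $\partial_jb(Y_w)\cdot\nabla g(Y_r)$ in the $j$-th coordinate direction, with the vector $\Xi_w$, and sum over $j$. This gives
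\[
\E\big[\Delta b(Y_w)\cdot\nabla g(Y_r)+\nabla b(Y_w):\nabla^2g(Y_r)\big]=\E\big[\nabla g(Y_r)\cdot\nabla b(Y_w)\,\Xi_w\big].
\]
Since $\int_{t_k}^rw^{-1/2}dw\le2\eta/\sqrt r$, we conclude that
\begin{equation}\label{eq:reduce}
\big|\E[(b(Y_{t_k})-b(Y_r))\cdot\nabla g(Y_r)]\big|\lesssim\frac{\eta LB}{\sqrt r}+\eta\sup_{w\in[t_k,r]}\big|\E[\nabla b(Y_w):\nabla^2g(Y_r)]\big| .
\end{equation}

\emph{(ii) Expansion of $\nabla^2g$.} Let $Z$ coincide with $Y$ up to time $r$ and follow \eqref{eq:LD} afterwards. Put $\psi=P_{s/2}\nabla f$ and $M_u=\E[\nabla\psi(Z_{r+s/2})|\cF_u]$, and let $\Gamma_u$ be the integrand of the martingale $M$. By \eqref{eq:classical}, $\|\psi(Z_{r+s/2})\|\le1$ and $\|\nabla\psi(Z_{r+s/2})\|\lesssim s^{-1/2}$. We apply the first bound of Lemma \ref{lem:IBP} to $\psi$ and the second to $\nabla\psi$. Together with \eqref{eq:commute} this yields, for $u\le r$,
\begin{equation}\label{eq:M}
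\|M_u\|\lesssim(s+r-u)^{-1/2},\qquad\|\Gamma_u\|\lesssim s^{-1},\qquad\|\nabla^2g(Y_r)-M_r\|\lesssim L\sqrt s .
\end{equation}
Let $\omega(z)=\min(z,1/z)^{1/2}$. For $v\le s$ we use the bound on $\Gamma$. For $j\ge0$ we use $\int_{v\ge2^js}\|\Gamma_{w-v}\|^2dv\le\|M_{w-2^js}\|^2\lesssim(2^js)^{-1}$. Summing over dyadic intervals gives
\begin{equation}\label{eq:weighted}
\int_0^w\frac{\|\Gamma_{w-v}\|^2}{\omega(v/s)}\,dv\lesssim\frac1s .
\end{equation}

\emph{(iii) Expansion of $\nabla b$.} We have $|\nabla b|\le L\sqrt d$, and $|\partial_{\mathbf e}b|\le L$ for unit vectors $\mathbf e$. The second estimate in \eqref{eq:classical}, applied to the heat semigroup, gives
\begin{equation}\label{eq:heat}
|\nabla^2H_vb|\lesssim L\sqrt{d/v},\qquad|\partial_{\mathbf e}\nabla H_vb|\lesssim L/\sqrt v,\qquad|\partial_{\mathbf e}\nabla^2H_vb|\lesssim L/v .
\end{equation}
By It\^o's formula,
\begin{equation}\label{eq:ito}
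\nabla b(Y_w)=\nabla H_wb(x)+\int_0^w\partial_{\mathsf f_u}\nabla H_{w-u}b(Y_u)\,du+\sqrt2\int_0^w\nabla^2H_{w-u}b(Y_u)\,dW_u .
\end{equation}
Put $\Lambda(v,u)=\|\nabla^2H_vb(Y_u)\|^2$. Pair \eqref{eq:ito} with $M_r$, and use \eqref{eq:M} and \eqref{eq:heat}. The first term gives at most $CL\sqrt{d/T}$, and so does the replacement of $\nabla^2g(Y_r)$ by $M_r$. The second term gives at most
\[
\frac{CLB}{\sqrt T}\int_0^w\frac{dv}{\sqrt{v(s+v)}}\lesssim\frac{LB}{\sqrt T}\log\frac{4T}s .
\]
To the third we apply the It\^o isometry, the Cauchy--Schwarz inequality and \eqref{eq:weighted}. Altogether,
\begin{equation}\label{eq:pair}
\big|\E[\nabla b(Y_w):\nabla^2g(Y_r)]\big|^2\lesssim\frac{L^2B^2}T\log^2\frac{4T}s+\frac1s\int_0^w\Lambda(v,w-v)\,\omega(v/s)\,dv .
\end{equation}

\emph{(iv) Summation over the scales.} Taking $w=T$ in \eqref{eq:ito} and using the It\^o isometry and \eqref{eq:heat}, we find the square function bound
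\begin{equation}\label{eq:square}
\int_0^T\Lambda(v,T-v)\,dv\lesssim L^2B^2 .
\end{equation}
It remains to compare $\Lambda(v,w-v)$ with $\Lambda(v,T-v)$. Let $\Psi=|\nabla^2H_vb|^2$. By \eqref{eq:heat}, $\Psi\lesssim L^2d/v$ and $|\nabla\Psi|\lesssim L^2\sqrt d\,v^{-3/2}$. It\^o's formula and \eqref{eq:IBP} give
\[
|\partial_u\Lambda(v,u)|=\big|\E[\nabla\Psi(Y_u)\cdot(\mathsf f_u+\Xi_u)]\big|\lesssim L^2B^2v^{-3/2}u^{-1/2}.
\]
We integrate this over $[w-v,T-v]$, an interval of length $T-w\le3s$. For $v\le T/2$, the difference of the two values of $\Lambda$ is at most $CL^2B^2v^{-1}\min(1,s/\sqrt{vT})$. For $v>T/2$ it is at most $CL^2B^2v^{-1}\sqrt{s/T}$. In both cases
\[
\Lambda(v,w-v)\le\Lambda(v,T-v)+CL^2B^2v^{-1}s^{1/2}(vT)^{-1/4}.
\]
Insert this in \eqref{eq:pair} and use $\int_0^\infty z^{-5/4}\omega(z)\,dz<\infty$. By \eqref{eq:reduce}, we may take
\[
N_1(r)^2\lesssim\eta^2L^2B^2\Big(\frac1r+\frac1{s^{3/4}T^{1/4}}\Big)+\frac{\eta^2}s\int_0^T\Lambda(v,T-v)\,\omega(v/s)\,dv .
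\]
By \eqref{eq:rs}, $\int_0^Ts^{-1}\omega(v/s)\,dr\lesssim1$ for every $v$. The claim \eqref{eq:N1} now follows from \eqref{eq:square}.

\medskip
\textbf{STEP 3: the noise.}
Put $\tau=r-t_k$, $\delta=\tau+s$, $\cP=H_\tau P_s$ and $\tilde g=\cP f$. The operator $\cP$ is of the type considered in Lemma \ref{lem:semigroup}. Let $(F',\mathsf a')$ be an independent copy of $(F_k,\mathsf a_k)$, and let $D=F_k-F'$. In this step all fields are evaluated at $y=Y_{t_k}$. Integrating out $W_r-W_{t_k}$ and using $\E\zeta_k=0$, we get
\begin{equation}\label{eq:noise}
\E[\zeta_k\cdot\nabla g(Y_r)]=\E\big[\zeta_k\cdot\big(\nabla\tilde g(y+\tau F_k)-\nabla\tilde g(y+\tau F')\big)\big].
\end{equation}
The normalization of $f$ reads $\E\,\cP|\nabla f|^2(y+\tau F_k)=\E\,\cP|\nabla f|^2(y+\tau F')=1$.

Fix a smooth $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Let $\lambda=6\varrho_k$. We split \eqref{eq:noise} using the weight $\chi(|D|/\lambda)$. If $|D|>\lambda$, then $V>\varrho_k$ and $|\zeta_k|\le3V$. So the part with weight $1-\chi$ is at most $C\|V\one_{\{V>\varrho_k\}}\|$. The other part equals
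\[
\tau\int_0^1\E\big[A(y):\nabla^2\tilde g(y+\tau F'+\theta\tau\tilde D)\big]\,d\theta,\qquad A=\chi\Big(\frac{|D|}\lambda\Big)\zeta_k\otimes D,\quad\tilde D=\chi\Big(\frac{|D|}{2\lambda}\Big)D .
\]
The field $\tilde D$ is $CL$-Lipschitz, and $\tau|\tilde D|\lesssim\tau\varrho_k\lesssim\sqrt\delta$ by \eqref{eq:rs}.

We now fix $\theta$ and condition on $(F_k,\mathsf a_k)$. The norms below refer to the remaining randomness, and $\|V_k\|:=\|V_k(y)\|$ is unaffected by the conditioning. Put $\tilde y=y+\tau F'+\theta\tau\tilde D$. By \eqref{eq:shift},
\[
\|\nabla\tilde g(\tilde y)\|\lesssim1,\qquad\|\nabla^2\tilde g(\tilde y)\|\lesssim\delta^{-1/2}.
\]
Let $M_u=\E[\nabla^2\tilde g(\tilde y)|\cF_u]$ for $u\le t_k$, with integrand $\Gamma_u$. The derivative of $y\mapsto\nabla\tilde g(\tilde y)$ differs from $\nabla^2\tilde g(\tilde y)$ by a term of norm at most $C\tau L\delta^{-1/2}\lesssim T^{-1/2}$. Lemma \ref{lem:IBP} therefore gives
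\[
\|M_u\|\lesssim\min\{\delta^{-1/2},(t_k-u)^{-1/2}\}\lesssim(\delta+t_k-u)^{-1/2}.
\]
In particular $\|M_0\|\lesssim T^{-1/2}$. On an interval where $\delta+t_k-u\in[2^j\delta,2^{j+1}\delta]$, the Cauchy--Schwarz inequality gives $\int\|\Gamma_u\|\,du\lesssim1$. Hence $\int_0^{t_k}\|\Gamma_u\|\,du\lesssim\log(4T/s)$.

Next, $|\nabla A|\lesssim L\sqrt d\,(|\zeta_k|+|D|)$, and the Malliavin derivative of $Y_{t_k}$ has operator norm at most $\sqrt2e$. By the Clark--Ocone formula, the martingale integrand of $A(y)$ has norm at most $CL\sqrt d\,(\mathsf a_k+\varsigma+\|V_k\|)$. Consequently
\[
\big|\E[A(y):M_{t_k}]\big|\lesssim T^{-1/2}\|A(y)\|+L\sqrt d\,(\mathsf a_k+\varsigma+\|V_k\|)\log(4T/s).
\]
From $|A|\lesssim(\mathsf a_k+V_k)\min(\mathsf a_k+\mathsf a'+V_k,\varrho_k)$ we get
\[
\|A(y)\|\lesssim(\mathsf a_k+\varsigma)(\mathsf a_k+\|V_k\|)+\|V_k(V_k\wedge\varrho_k)\| .
\]
Averaging over $(F_k,\mathsf a_k)$, we may take
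\[
N_2(r)\lesssim\|V\one_{\{V>\varrho_k\}}\|+\frac\eta{\sqrt T}\big(\varsigma^2+\varsigma\|V\|+\|V(V\wedge\varrho_k)\|\big)+\eta L\sqrt d\,(\varsigma+\|V\|)\log\frac{4T}s .
\]
By \eqref{eq:count} and $\eta^2\varrho_k^2\le2T$,
\[
\int_0^TN_2^2\,dr\lesssim\eta^2(\varsigma^2+\E V^2)(\varsigma^2+Ld)+\E\big[V^2\min(T,\eta^2V^2)\big].
\]
Together with \eqref{eq:action} and \eqref{eq:N1}, this proves the proposition.
\end{proof}

\subsection{Proof of Proposition \ref{prop:local}}

\textbf{STEP 4: removal of the large noise.}
Let $\bar X$ be SGLD started at $x$. Define
\[
\theta_k=\zeta^{\xi_k}(x),\qquad I_k=\one_{\{a_{\xi_k}>\varrho_k\}},\qquad p_k=\E I_k,\qquad j_k=\theta_kI_k-\E[\theta_kI_k].
\]
By Chebyshev's inequality, $p_k\le\eta\bar a^2<1/2$. Let $\Theta$ and $S$ be the piecewise linear paths that start at $0$ and have slopes $\theta_k$ and $j_k$ on $[t_k,t_{k+1}]$. A star denotes the maximal norm of a path on $[0,T]$, and $X^*=\max_{u\le T}|\bar X_u-x|$.

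\emph{Moment bounds.} Let $a,a'$ be independent copies of $a_\xi$. By \eqref{eq:count} and Doob's inequality,
\begin{equation}\label{eq:large}
\begin{gathered}
\frac{\E S^{*2}}T\lesssim\frac\eta T\,\E\big[a^2\min(T,\eta^2a^2)\big]=\cT(a_\xi;\eta,T),\qquad\sum_k\eta_kp_k\le\eta^2\bar a^2,\\
\sum_k\eta_k\big(\E[a_{\xi_k}I_k]\big)^2\le\eta^2\,\E\big[aa'(a\wedge a')^2\big]\le\eta^2\bar a^4 .
\end{gathered}
\end{equation}
Gr\"onwall's inequality gives $X^*\lesssim T|b(x)|+W^*+\Theta^*$. Since $\E\Theta^{*2}\lesssim\eta T\bar a^2\le T$, we have $L^2\,\E X^{*2}\lesssim G$.

At the grid points, $\Theta-S$ is a martingale with independent increments of size $O(\sqrt T)$ and total variance $O(T)$. Rosenthal's inequality gives $\E(\Theta-S)^{*4}\lesssim T^2$. Thus $X^*\lesssim S^*+X^\circ$, where $X^\circ=T|b(x)|+W^*+(\Theta-S)^*$ satisfies $L^4\,\E(X^\circ)^4\lesssim G^2$. It follows that, whenever $0\le V\le2\ell X^*$,
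\begin{equation}\label{eq:V}
\E V^2\lesssim\frac{\ell^2G}{L^2},\qquad\E\big[V^2\min(T,\eta^2V^2)\big]\lesssim\frac{\E S^{*2}}T+\eta^2\frac{\ell^4G^2}{L^4}.
\end{equation}

\emph{The shift.} Let $\cG$ be generated by all the $I_k$ and by the values of $\xi_k$ on $\{I_k=1\}$. The path $h_u=(u/T)S_T-S_u$ is $\cG$-measurable and vanishes at $0$ and $T$. The process $Y=\bar X+h$ satisfies $Y_T=\bar X_T$, and it is the Euler process with fields
\[
F_k(y)=b^{\xi_k}(y-h_{t_k})-j_k+S_T/T .
\]
Given $\cG$, these fields are independent, and $F_k$ is deterministic if $I_k=1$. If $I_k=0$, its centered part is $\zeta^{\xi_k}(z)-\bar\zeta_k(z)$, where $z=y-h_{t_k}$ and
\[
\bar\zeta_k(z)=\E[\zeta^{\xi_k}(z)\,|\,I_k=0]=-\E[\zeta^{\xi_k}(z)I_k]/(1-p_k).
\]
So Proposition \ref{prop:truncated} applies conditionally on $\cG$, with
\[
\mathsf a_k=(1-I_k)\big(a_{\xi_k}+\E[a_{\xi_k}|I_k=0]\big),\qquad\varsigma^2=8\bar a^2,\qquad V_k(y)=2\ell\,|y-h_{t_k}-x| .
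\]
In particular $V\le2\ell X^*$. By convexity, $\epsilon(x)$ is at most the expectation of the conditional bound. It remains to estimate the terms involving $B$ and $q_k$.

We have $|F_k(Y_{t_k})|\le|b(x)|+LX^*+|\theta_k-j_k|+S^*/T$ and $\E[|\theta_k-j_k|^2|\cG]\lesssim\bar a^2$. Hence
\[
\eta^2L^2\,\E B^2\lesssim\eta^2L(G+\bar a^2)+\E S^{*2}/T .
\]
With $z=\bar X_{t_k}$, the bias is
\[
q_k(Y_{t_k})=b(z)-b(z+h_{t_k})+S_T/T+\E[\theta_kI_k]+I_k\big(\zeta^{\xi_k}(z)-\theta_k\big)+(1-I_k)\bar\zeta_k(z).
\]
Here $|\zeta^{\xi_k}(z)-\theta_k|\le2L|z-x|$, and $I_k$ is independent of $z$. Also $|\bar\zeta_k(z)|\le2\E[a_{\xi_k}I_k]+2p_k\ell|z-x|$. By \eqref{eq:large},
\[
\sum_k\eta_k\,\E|q_k(Y_{t_k})|^2\lesssim\E S^{*2}/T+\eta^2\bar a^4+\eta^2\bar a^2G .
\]
Combining these two bounds with \eqref{eq:large} and \eqref{eq:V} proves Proposition \ref{prop:local}.\qed

\section{Discussion}\label{sec:disc}

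\subsection{Convergence to the target distribution}

Corollary \ref{cor:constant} with $p=3$, together with (F1) and Pinsker's inequality, gives the following guarantee.

\begin{corollary}
Let Assumptions \ref{ass:b} and \ref{ass:pi} hold in case (B). Put $M=M_d+\sqrt L\,\E\sigma_\xi^3$, and let $0<\varepsilon\le1$. With $\eta=c\varepsilon/\sqrt{\kappa M}$, after
\[
O\Big(\frac{\sqrt{\kappa M}}{\alpha\varepsilon}\log\Big(2+\frac{\KL(\rho_0\|\pi)}{\varepsilon^2}\Big)\Big)
\]
iterations the law of SGLD is within $\varepsilon$ of $\pi$ in $\sqrt{\KL}$, in total variation and in $\sqrt\alpha\,W_2$. For ULA the prefactor of the logarithm is $\kappa^{3/2}\sqrt d/\varepsilon$.
\end{corollary}

\subsection{Sharpness}

\paragraph{Moments of the noise.} The next example is of the type used in \cite{XR}; see also the spiked noise in \cite{PaW}.

\begin{proposition}\label{prop:lower1}
Let $d=1$, $U(x)=x^2/2$, $\rho_0=\delta_0$ and $b^\xi(x)=-x+\xi$. Suppose that $\xi$ is symmetric and $\mathbb P(|\xi|>u)=u^{-q}$ for $u\ge1$, where $2<q<4$. Then for small $\eta$ and every grid time $t>0$,
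\[
\KL(\bar\rho_t\|\rho_t)\gtrsim\frac{\eta^{q-1}(t\wedge1)^{1-q/2}}{\log(1/\eta)} .
\]
\end{proposition}

\begin{proof}
Put $t'=t\wedge1$, $\lambda^2=20t'\log(1/\eta)$ and $A=\{|y|>\lambda\}$. The law $\rho_t$ is centered Gaussian with variance at most $2t'$, so $\rho_t(A)\le2\eta^5$.

The variable $\bar X_t$ is a sum of independent symmetric terms. At least $t'/(2\eta)$ of them are of the form $c_k\xi_k$ with $c_k\ge\eta/4$. L\'evy's inequality for the largest term gives
\[
\bar\rho_t(A)\gtrsim\frac{t'}\eta\Big(\frac\eta\lambda\Big)^q\gtrsim\frac{\eta^{q-1}t'^{\,1-q/2}}{\log^2(1/\eta)} .
\]
In particular $\bar\rho_t(A)/\rho_t(A)\ge1/\eta$. Conclude with $\KL(\bar\rho_t\|\rho_t)\ge\bar\rho_t(A)\big[\log(\bar\rho_t(A)/\rho_t(A))-1\big]$.
\end{proof}

This noise has all moments of order $p<q$. Taking $t\ge1$ shows that the exponent $p-1$ cannot be improved for $2\le p<3$. Taking $t=\eta$ shows that no moment of order below four gives the rate $\eta^2$ uniformly down to $t=0$.

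The term $\sigma^4\eta^2$ is also necessary. For $\xi\sim N(0,\sigma^2)$, the invariant law of the same chain is Gaussian with variance $(2+\eta\sigma^2)/(2-\eta)$. Its divergence from $\pi$ is of order $\eta^2(1+\sigma^2)^2$ when $\eta(1+\sigma^2)\le1$.

\paragraph{Dimension and condition number.} The bound $\kappa L^2d\eta^2$ for ULA is attained. The example couples one slow coordinate to many fast ones. A construction in the same spirit is used for Heun's method in \cite{CCLZ}.

\begin{proposition}\label{prop:lower2}
For every sufficiently large integer $n$ and every multiple $d$ of $n+1$, there is a potential on $\R^d$ with $L\lesssim1$ and $\alpha\gtrsim1/n$ such that ULA started from $\pi$ satisfies
\[
\liminf_{\eta\to0}\ \eta^{-2}\sup_k\KL(\bar\rho_{T_k}\|\pi)\gtrsim nd .
\]
\end{proposition}

\begin{proof}
By tensorization it suffices to treat $d=n+1$. Fix an odd function $\psi\in C_c^\infty(\R)$, nonnegative on $\R_+$ and not identically zero, and a small constant $\varepsilon>0$. Put $\Theta_z(g)=g+\varepsilon\psi(g)\sin z$. For independent standard Gaussians $z,g_1,\dots,g_n$, let $\pi$ be the law of
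\[
(x,y_1,\dots,y_n)=\big(\sqrt n\,z,\ \Theta_z(g_1),\dots,\Theta_z(g_n)\big).
\]
This map is $C\sqrt n$-Lipschitz, so $\alpha\gtrsim1/n$. The potential is $U=z^2/2+\sum_iu(z,y_i)$ with $z=x/\sqrt n$, where $e^{-u(z,\cdot)}$ is the density of $\Theta_z(g_1)$. Up to a constant, $u-y^2/2$ is smooth, periodic in $z$ and compactly supported in $y$. Hence $L\lesssim1$.

Let $v=(\partial_z\Theta_z)\circ\Theta_z^{-1}$. The continuity equation for $e^{-u}$ reads $u_z=v_y-u_yv$. Choose $\chi(z,y)$ with $\chi_y=v$ and $\int\chi_ze^{-u}dy=0$. All derivatives of $\chi$ are bounded. For $\Phi=nz+\sum_i\chi(z,y_i)$ we compute
\[
\cL\Phi=-z+\frac1n\sum_i\chi_{zz}-\Big(z+\sum_iu_z\Big)\frac1n\sum_i\chi_z .
\]
Given $z$, the sums of $u_z$ and of $\chi_z$ have independent, bounded, centered terms. Thus $\pi((\cL\Phi)^2)\lesssim1$. On the other hand,
\[
\pi(\nabla^2U:\nabla^2\Phi)=n\,\pi(u_{yy}v_y)+O(1)=n\big(\varepsilon\,\E[\cos z]\,\E[g_1\psi(g_1)]+O(\varepsilon^2)\big)+O(1)\gtrsim n .
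\]

We now use the expansion of Talay and Tubaro \cite{TT}; in this paragraph the error terms may depend on $n$. The drift is a stable linear map plus a bounded field. So ULA converges to an invariant law $\pi_\eta$, whose moments are bounded uniformly for small $\eta$, and $\pi_\eta\to\pi$ by Theorem \ref{thm:main}(a). Taylor expansion of one step in stationarity gives
\[
\pi_\eta(\cL\Phi)=-\eta\,\pi(A\Phi)+o(\eta),\qquad A\Phi=\tfrac12b\cdot\nabla^2\Phi\,b+b\cdot\nabla\Delta\Phi+\tfrac12\Delta^2\Phi .
\]
Integrate the identity $\cL^2\Phi=2A\Phi+\cL b\cdot\nabla\Phi+2\nabla b:\nabla^2\Phi$ against $\pi$, and use $\pi(\cL b\cdot\nabla\Phi)=-\pi(\nabla b:\nabla^2\Phi)$. This gives $2\pi(A\Phi)=\pi(\nabla^2U:\nabla^2\Phi)$. The function $\cL\Phi$ is centered under $\pi$ and has linear growth. Testing \eqref{eq:DV} with a suitable multiple of it yields
\[
\KL(\pi_\eta\|\pi)\ge(1-o(1))\,\frac{\eta^2\,\pi(A\Phi)^2}{2\,\pi((\cL\Phi)^2)}\gtrsim n^2\eta^2 .
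\]
Lower semicontinuity of $\KL$ finishes the proof.
\end{proof}

\subsection{Limitations}

We do not claim that the cross term $\sigma^2Ld$ in case (B), the constants in case (G), or the logarithm in $J$ are optimal. Like \cite{LW}, we assume that each realization $b^\xi$ is Lipschitz. The Wasserstein results of \cite{PaW,XR} allow less regular noise, and under strong convexity the Wasserstein bounds of \cite{PeW,PaW} depend better on $\kappa$ than those implied here. Our theorem therefore does not contain these results.

\appendix
\section{Proofs omitted from Section \ref{sec:main}}

\subsection{Proof of Lemma \ref{lem:moments}}

By (F1), $\frac\alpha4\mu(|y-x_\pi|^2)\le\frac d2+\KL(\mu\|\pi)$ for every $\mu$. By duality, $\pi(e^{\alpha|y-x_\pi|^2/4})\le e^{d/2}$.

The map $y\mapsto y+b(y)/(2L)$ is bi-Lipschitz, has Jacobian at least $2^{-d}$, and lowers $U$ by at least $3|b(y)|^2/(8L)$. Changing variables in $\int e^{-U}$ gives $\pi(e^{3|b|^2/(8L)})\le2^d$.

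Hence $\pi$ satisfies \eqref{eq:expmom} with $K=d$. By the Cauchy--Schwarz inequality, a law $h\pi$ satisfies it with $K=d+\log\pi(h^2)$. An $R$-admissible point mass satisfies it with $K=R$, by \eqref{eq:bgrowth}.

In view of (F2), it remains to bound $\pi(h_T^2)$ for $\rho_0=\delta_x$ and $T=1/(4L)$. Integrating the Harnack inequality in \eqref{eq:classical} against $\pi$, we get
\[
(P_Tf(x))^2\,\pi\big(e^{-CL|x-y|^2}\big)\le\pi(f^2).
\]
By duality and Jensen's inequality, $\log\pi(h_T^2)\le CL\,\pi(|x-y|^2)\lesssim R$.\qed

\subsection{Proof of Proposition \ref{prop:LSI}}

We follow the perturbation strategy of Aida and Shigekawa \cite{AS}. Time-uniform LSIs under other hypotheses are proved in \cite{MRW}.

Let $\theta=1/100$. By Lemma \ref{lem:moments} and (F2), $\pi(h_t^2)\le e^{\theta/\kappa}$ once $t\ge C\alpha^{-1}\log(\kappa(3+R))$. H\"older's inequality then gives $\|h_t\|_{1/2}\ge1/\pi(h_t^2)\ge e^{-\theta/\kappa}$. After a further time $C\alpha^{-1}\log(3\kappa)$, (F3) shows that $h=h_t$ satisfies
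\[
\pi(h^{24\kappa})\le e^{12\theta},\qquad\pi(h^{-24\kappa})\le e^{24\theta}.
\]
Let $P=P_{1/L}$ and $\nu=(Ph)\pi=\rho_{t+1/L}$. By (F4) and Jensen's inequality, $|\nabla\log Ph|^2\le3L\log\big(Ph^2/(Ph)^2\big)$. The Cauchy--Schwarz and Jensen inequalities then give
\[
\pi\big(e^{2|\nabla\log Ph|^2/\alpha}\big)\le\pi(h^{24\kappa})^{1/2}\,\pi(h^{-24\kappa})^{1/2}\le e^{18\theta},\qquad\pi(1/Ph)\le e^\theta .
\]
Let $\mu$ have a bounded Lipschitz density with respect to $\nu$, so that $\KL(\mu\|\pi)<\infty$. By the LSI for $\pi$ and \eqref{eq:DV},
\[
\KL(\mu\|\pi)\le\frac1\alpha I(\mu\|\nu)+\frac1\alpha\mu(|\nabla\log Ph|^2)\le\frac1\alpha I(\mu\|\nu)+\frac12\KL(\mu\|\pi)+9\theta .
\]
Using \eqref{eq:DV} again, we obtain
\[
\KL(\mu\|\nu)=\KL(\mu\|\pi)-\mu(\log Ph)\le2\KL(\mu\|\pi)+\theta\le\frac4\alpha I(\mu\|\nu)+37\theta .
\]
In functional form, $\Ent_\nu(g^2)\le\frac{16}\alpha\nu(|\nabla g|^2)+0.37\,\nu(g^2)$.

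If $g$ vanishes on a set of $\nu$-measure at least $1/2$, then $\Ent_\nu(g^2)\ge\nu(g^2)\log2$. We apply this to the positive and negative parts of $g$ minus its median. Since $\log2-0.37>0.32$, this gives $\operatorname{Var}_\nu g\le\frac{50}\alpha\nu(|\nabla g|^2)$. Finally, Rothaus's lemma \cite{Rothaus} states that $\Ent_\nu(g^2)\le\Ent_\nu((g-\nu(g))^2)+2\operatorname{Var}_\nu g$. Hence $\Ent_\nu(g^2)\le\frac{140}\alpha\nu(|\nabla g|^2)$, which is LSI$(\alpha/70)$.\qed

\subsection{Proof of Lemma \ref{lem:average}}

We may assume $\eta\le T$. In case (B), Proposition \ref{prop:local} with $a_\xi=\sigma_\xi$ and $\ell=0$ gives
\[
\epsilon(x)\lesssim M_d\eta^2+\cT(\sigma_\xi;\eta,T)+\eta^2(L+\sigma^2)|b(x)|^2 .
\]
By \eqref{eq:DV} and \eqref{eq:expmom}, $\mu(|b|^2)\le8L\,(K+\KL(\mu\|\nu))$, and the claim follows.

In case (G), put $z=L^2|x-x_\pi|^2$ and $\Sigma=\sigma^2+\kappa Ld+z$. If $\eta z\le1/32$, Proposition \ref{prop:local} applies with $a_\xi=\sigma_\xi+2\sqrt z$ and $\ell=2L$. With \eqref{eq:bgrowth}, it gives
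\begin{equation}\label{eq:fine}
\epsilon(x)\lesssim\eta^2\Sigma^2+\cT(\sigma_\xi;\eta,T).
\end{equation}
For the remaining starting points we use the cruder bound
\begin{equation}\label{eq:crude}
\epsilon(x)\lesssim d+\eta\Sigma .
\end{equation}
To prove it, let $x_0=x$ and $x_{k+1}=x_k+(t_{k+1}-t_k)b(x_k)$. Put $\theta_k=\zeta^{\xi_k}(x_k)$, and let $S$ be the piecewise linear path from $0$ with slopes $\theta_k$. Since $|x_k-x|\lesssim T|b(x)|$, we have $|b(x_k)|^2+\E|\theta_k|^2\lesssim\Sigma$ and $\E S^{*2}\lesssim\eta T\Sigma$. Gr\"onwall's inequality gives $\max_k|\bar X_{t_k}-x_k|\lesssim S^*+W^*$.

The process $Y_u=\bar X_u+(u/T)S_T-S_u$ starts at $x$ and ends at $\bar X_T$. On the $k$-th step its drift is $b^{\xi_k}(\bar X_{t_k})-\theta_k+S_T/T$. This differs from $b(Y_u)$ by at most
\[
C\big(S^*/T+LW^*+\eta L(|b(x_k)|+|\theta_k|)\big).
\]
Girsanov's theorem, applied conditionally on all the $\xi_k$, yields \eqref{eq:crude}.

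Now put $w=\alpha|x-x_\pi|^2$, so that $z=\kappa Lw$. The step size condition gives $\eta(\sigma^2+\kappa LK)\le c$. Combining \eqref{eq:fine} and \eqref{eq:crude}, we find
\[
\epsilon\lesssim M_K\eta^2+\cT(\sigma_\xi;\eta,T)+\psi,\qquad\psi=d\min(\eta z,\eta^2z^2)\,\one_{\{w>32K\}} .
\]
Since $\psi\le\gamma w$, formula \eqref{eq:DV} applied to $\psi/(16\gamma)$ gives
\[
\mu(\psi)\le16\gamma\KL(\mu\|\nu)+\nu\big(\psi e^{w/16}\big).
\]
Finally, $w^2e^{w/16}\one_{\{w>32K\}}\lesssim e^{w/8-K}$. By \eqref{eq:expmom}, $\nu(\psi e^{w/16})\lesssim d\kappa^2L^2\eta^2\le M_K\eta^2$.\qed

\end{document}
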